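# The local limit of loop–O(n) planar maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study planar maps with bounded face degrees decorated by a loop–$O(n)$ model, for every $n>0$ and arbitrary non-negative face weights. We prove that, as the number of edges goes to infinity, these maps converge locally to an infinite loop-decorated map, which is one-ended and recurrent. The convergence is quenched, with exponentially small error probabilities. It covers triangulations and rigid or non-rigid quadrangulations, in all phases. As a consequence, the model has no first-order phase transition.

The proof uses no asymptotic enumeration. Following Aïdékon, Da Silva and Hu, we split the map into small discs and a negligible remainder, and we study the chain of loops nested around a typical point. We show that this chain can come down from infinity in only one way.

## 1 Introduction

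A large decorated planar map can be examined at two scales. Globally, it is expected to resemble a surface of two-dimensional quantum gravity. Around a typical edge, it is expected to resemble an infinite decorated map, the analogue of an infinite-volume Gibbs state. The existence of this **local limit** is a prerequisite for questions such as the recurrence of simple random walk.

In this paper we construct the local limit for the loop–$O(n)$ model. We work with general face weights, as in Borot, Bouttier and Guitter [BBG12b], and we assume neither criticality nor exact solvability.

### 1.1 Loop–O(n) planar maps

**Definition of the model.** Maps are planar and rooted at an oriented edge, and may have multiple edges and self-edges. We write $|\mathfrak m|$ for the number of edges. A *loop configuration* is a family of vertex-disjoint simple cycles of the dual map. An edge is *crossed* if its dual belongs to a loop.

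A face is either *empty* or has exactly two crossed sides. In the second case, the other sides form two arcs, of lengths $i$ and $j$ say, and the face has *type* $(i,j)$. Given $n>0$ and non-negative weights $(q_k)$ and $(h_{i,j})$, a loop-decorated map has weight
$$
\mathsf w(\mathfrak m)=n^{\#\text{loops}}\prod_{f\text{ empty}}q_{\deg f}\prod_{f\text{ of type }(i,j)}h_{i,j}.
$$

> *Throughout, $n>0$ is arbitrary, finitely many weights are non-zero, $h_{i,j}=h_{j,i}$, $h_{0,0}=0$, and some $h_{i,j}$ is positive. We write $\Delta$ for the largest degree of a face of positive weight.*

Let $Z_N$ be the total weight of loop-decorated maps with $N$ edges, and let $\mathfrak m_N$ have law $\mathsf w/Z_N$. Limits are always taken along the integers $N$ with $Z_N>0$.

**Examples.**

- The classical model on triangulations [Kos89] has $q_3=g$ and $h_{1,0}=h_{0,1}=h$. For $n=1$ it describes Ising interfaces. For $g=0$ it is the self-dual Fortuin–Kasteleyn (FK) model with cluster weight $n^2$.
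- The rigid model on quadrangulations [BBG12a] has $q_4=g$ and $h_{1,1}=h$.
- Allowing $h_{2,0}=h_{0,2}>0$ as well gives the non-rigid model on quadrangulations.

### 1.2 Previously known results on local limits

**Undecorated maps.** Local limits were constructed for triangulations by Angel and Schramm [AS03], for quadrangulations by Krikun [Kri05], and for Boltzmann maps in [BS14, Ste18]. Quenched convergence is proved in [Stu22]. Budzinski [Bdz22], building on [BL21], classified Markovian infinite triangulations and deduced large deviation estimates for pattern counts. His result is the closest to ours in spirit.

**FK and Ising maps.** For self-dual FK maps, the local limit comes from Sheffield's bijection [She16], and Chen [Che17] proved that it is recurrent. Scaling limits for this family have recently been announced [OAI26]. For Ising triangulations, Albenque, Ménard and Schaeffer [AMS21] obtained the local limit from the algebraicity of the partition functions. They proved recurrence at and around the critical temperature.

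**Loop–O(n) maps.** Explicit solutions are available for special weights [BBG12a, BBG12b]. For the rigid model with $n\le2$, see [Bud18, Kam24] for the phase diagram and perimeter exponents, [CCM20] for the cascade of loop lengths, and [ADH26] for the scaling limit of the volume. Nesting statistics are studied in [BBD23], and peeling explorations in [Bud18, Kor22].

To our knowledge, no local limit was known outside the FK and Ising cases. The method of [AS03] requires the asymptotics of the partition functions as $N\to\infty$. These depend on the phase, and are hard to obtain without an explicit solution.

### 1.3 Main results and outline

**Statement of the results.** For an oriented edge $e$, let $B_r(\mathfrak m,e)$ be the submap spanned by the vertices within distance $r$ of the origin of $e$, with its crossed edges marked. We omit $e$ when it is the root.

**Theorem A.** *There is a random infinite loop-decorated map $\mathfrak m_\infty$, with finite vertex degrees, with the following property. For all $r\ge1$, all $\mathfrak b$ and all $\varepsilon>0$, there is $C$ such that*
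$$
\mathbb P\left(\left|\frac{\#\{e:B_r(\mathfrak m_N,e)=\mathfrak b\}}{2N}-\mathbb P\big(B_r(\mathfrak m_\infty)=\mathfrak b\big)\right|>\varepsilon\right)\le Ce^{-N/C}.
$$
*In particular, $\mathfrak m_N\to\mathfrak m_\infty$ in distribution for the local topology.*

**Theorem B.** *The degree of the root vertex of $\mathfrak m_\infty$ has an exponential tail. Almost surely, $\mathfrak m_\infty$ is one-ended, all its loops are finite, and both $\mathfrak m_\infty$ and its dual are recurrent.*

In particular, infinite Ising triangulations are recurrent at every temperature.

**Theorem C.** *The free energy $\lim N^{-1}\ln Z_N$ is a continuously differentiable function of $n$ and of the non-zero weights.*

The same limit appears in the free-volume ensemble of [ADH26].

**Corollary D.** *Consider the Boltzmann rigid loop–$O(n)$ quadrangulation of perimeter $2p$, with $n\in(0,2]$ and non-generic critical weights. As $p\to\infty$, the frequency of each ball converges in probability to its probability under $\mathfrak m_\infty$.*

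**Strategy.** We borrow two ideas from [ADH26]. The first is that almost all of the map lies in small, conditionally independent discs. The second is that a many-to-one formula reduces the study of these discs to one chain of nested loops. In [ADH26] the chain starts from a long boundary. Here we let it come from infinity.

1. We decompose the map into a branching process of discs. Having $N$ edges costs only $e^{-o(N)}$, so exponential concentration survives the conditioning. The frequencies of perimeters then form an invariant measure for the mean matrix.
2. The invariant measure is unique. The reason is that the chain of nested loops crosses each level with a kernel of rank one, up to constants.
3. Faces that lie in no small disc are negligible, so this measure determines all local statistics.

Reading a local limit from the subtrees of a branching process goes back to Aldous [Ald91]. The random walk of Section 2.3 is due to Budd [Bud16, Bud18].

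**Organisation of the paper.** Section 2 contains preliminaries. Sections 3, 4 and 5 carry out the three steps above. Section 6 bounds the vertex degrees and concludes. We write $a\asymp b$ when $a/b$ lies between two positive constants depending only on the weights.

## 2 Preliminaries

### 2.1 The peeling tree

A **disc** is a loop-decorated map whose root face is avoided by the loops and carries no weight. Its *perimeter* is the degree of the root face, and its other faces are *internal*. The single vertex is the disc of perimeter $0$, with weight $1$. We only consider discs of positive weight. Let $Z_{\ell,N}$ be the total weight of discs with perimeter $\ell$ and $N$ edges, and $F_\ell=\sum_NZ_{\ell,N}$.

Erasing the crossed edges leaves connected components, called *clusters*. The cluster of the root is the **gasket**. The faces visited by a loop form a *ring*, with an outer length $k\ge1$ and an inner length $m\ge0$. This ring has at most $k+m$ faces. Since each edge has two sides, the sum of $k+m$ over all loops is at most twice the number of uncrossed edges. So at least a third of the edges are uncrossed, and the same holds for maps without a boundary.

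Set $H(x,y)=\sum h_{i,j}x^iy^j$. The total weight of rings with lengths $(k,m)$, rooted at an outer edge and including the factor $n$, is
$$
A_{k,m}=nk\sum_{j\ge1}\frac1j\,[x^ky^m]H(x,y)^j .\tag{2.1}
$$

Take a disc of perimeter $\ell\ge1$ and look at the face on the other side of its root edge. There are three possible **steps**.

- **Face step.** The face is empty, of degree $k$. Erasing the root edge leaves one disc, of perimeter $\ell+k-2$.
- **Loop step.** The face lies in a ring with lengths $(k,m)$. Erasing the root edge and the edges crossed by this loop leaves an *inner* disc of perimeter $m$ and an outer disc of perimeter $\ell+k-2$.
- **Bridge step.** The face is the root face. Erasing the root edge leaves two discs whose perimeters add up to $\ell-2$.

We call the resulting discs the *children*, and list the inner child first in a loop step. With fixed rules for rooting them, the decomposition is bijective. Hence
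$$
F_\ell=\sum_{k\ge1}\hat q_kF_{\ell+k-2}+\sum_{i+j=\ell-2}F_iF_j,\qquad \hat q_k:=q_k+\sum_{m\ge0}A_{k,m}F_m .\tag{2.2}
$$

Iterating gives the **peeling tree**. Its *nodes* $v$ are the discs $\mathfrak d_v$ of positive perimeter $\ell_v$ met along the way. They are in bijection with the uncrossed edges. Any two of these discs are either nested or disjoint submaps.

### 2.2 Critical weights

Fix once and for all a pair $(a,b)$ with $a\ge1$ and $h_{a,b}>0$. The *standard ring of order $j$* consists of $2j$ faces of type $(a,b)$, with the arcs of length $a$ outside, and with its interior filled by a path of $jb$ edges. Its outer length is $2ja$.

Opening the root edge into a face of degree $2$ identifies maps with $N$ edges rooted at an uncrossed edge with discs of perimeter $2$ and $N+1$ edges. Since the law of $\mathfrak m_N$ is invariant under uniform re-rooting,
$$
Z_{2,N+1}\le Z_N\le3Z_{2,N+1}.\tag{2.3}
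$$

Multiplying the weight of each face of degree $k$ by $t^{k/2}$ does not change the law of $\mathfrak m_N$.

**Lemma 2.1.** *There is a choice of $t$ for which all $F_\ell$ are finite and $Z_N=e^{o(N)}$.*

*Proof.* A bridge step gives $Z_{\ell+2,N+1}\ge Z_{\ell,N}$. A loop step with a standard ring turns a disc of perimeter $2ja$ into a disc of perimeter $2$. So for each even $\ell$ there are $w_\ell>0$ and $r_\ell$ such that
$$
Z_{2,N+r_\ell}\ge w_\ell Z_{\ell,N}.\tag{2.4}
$$
Combining the case $\ell=6$ with a bridge step, we get, for $r=r_6+1$,
$$
Z_{2,N+r}\ge w_6\sum_{N_1+N_2=N}Z_{2,N_1}Z_{2,N_2}.\tag{2.5}
$$
Thus $w_6Z_{2,N-r}$ is supermultiplicative, and it grows at most exponentially. By Fekete's lemma, $Z_{2,N}^{1/N}$ converges along its support to some $1/t\in(0,\infty)$. We rescale by this $t$.

By (2.5), the series $\sum_NZ_{2,N}x^N$ is at most $1/(w_6x^r)$ for $x<1$. Hence $F_2<\infty$. Then (2.4) gives $F_\ell<\infty$ for even $\ell$, and $F_\ell^2\le F_{2\ell+2}$ handles odd $\ell$. ∎

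**From now on the weights are normalised as in Lemma 2.1.** Let $\mathbb L=\{\ell\ge1:F_\ell>0\}$. This is the set of positive even integers if $\hat q_k=0$ for all odd $k$, which we call the *bipartite case*. Otherwise it is the set of all positive integers.

For $\ell\in\mathbb L$, let $\mathbb P^{(\ell)}=\mathsf w/F_\ell$ on discs of perimeter $\ell$. Given the first step, the children are independent with laws of the same form. So the peeling tree is a branching process whose types are the perimeters.

### 2.3 The gasket and its random walk

Under $\mathbb P^{(\ell)}$ the gasket is a Boltzmann map with face weights $\hat q$ [BBG12a]. We use one classical formula for such maps.

**Proposition 2.2** ([BDG04, BG12]; see [BCM19] for finiteness). *Let $\hat q$ be face weights whose partition functions are finite for every perimeter, with $\hat q_k>0$ for some $k\geq 3$. Give weight $t\in(0,1]$ to each unmarked vertex. Then the total weight of maps of perimeter $\ell$ with a marked vertex is*
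$$
W^\bullet_\ell(t)=[z^\ell]\big((1-S_tz)^2-4R_tz^2\big)^{-1/2}=\frac1\pi\int_0^\pi\big(S_t+2\sqrt{R_t}\cos\theta\big)^\ell\,d\theta .
$$
*Here $R_t>0$ and $S_t\ge0$ are finite, continuous and non-decreasing in $t$, and $S_t=0$ exactly in the bipartite case.*

Set $\gamma=S_1+2\sqrt{R_1}$ and $f_\ell=F_\ell\gamma^{-\ell}$.

**Lemma 2.3.** *We have $f_\ell\le1$ and $f_{2\ell}^{1/\ell}\to1$. Moreover, $f_{\ell'}\le Cf_\ell$ whenever $\ell\in\mathbb L\cup\{0\}$ and $\ell'\ge\ell-1$.*

*Proof.* Since $F_\ell=\int_0^1W^\bullet_\ell(t)\,dt$, the $f_\ell$ are the moments of a probability measure on $[-1,1]$ whose support contains $1$. This gives the first two claims. It also gives $f_{\ell'}\le f_\ell$ for $\ell$ even and $\ell'\ge\ell$.

For even $\ell\ge2$, (2.2) gives $f_\ell\ge\gamma^{-2}f_{\ell-2}\geq\gamma^{-2}f_{\ell-1}$. For odd $\ell\ge3$ in $\mathbb L$, it gives $f_\ell\ge\gamma^{-2}f_1f_{\ell-3}$, where $f_1>0$ and $\ell-3$ is even. The case $\ell=1$ is trivial. ∎

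Define a measure on $\mathbb Z$ by
$$
\nu(k-2)=\hat q_k\gamma^{k-2}\quad(k\ge1),\qquad \nu(-j-2)=2F_j\gamma^{-j-2}\quad(j\ge0).
$$
The *weight* of a path in $\mathbb Z$ is the product of $\nu$ over its increments. We need the following total weights:

- $G(\ell,m)$, for paths from $\ell$ to $m$ that stay positive;
- $P(\ell,k)$, for paths from $\ell$ stopped on leaving the positive integers, and ending at $-k\le0$;
- $\lambda(d)$, for paths from $0$ stopped on becoming negative, and ending at $-d$.

Set $u(\ell)=P(\ell,0)$, $u(0)=1$ and $T(k)=\sum_{j\in\mathbb L}\lambda(j+k)$.

Under $\mathbb P^{(\ell)}$, the mean number of children of perimeter $m$, not counting the inner child of a loop step, is $\nu(m-\ell)f_m/f_\ell$. Iterating gives the **many-to-one formulas**
$$
\mathbb E^{(\ell)}\big[\#\{\text{gasket nodes of perimeter }m\}\big]=G(\ell,m)\frac{f_m}{f_\ell},\qquad \mathbb E^{(\ell)}\big[\#\{\text{gasket vertices}\}\big]=\frac{u(\ell)}{f_\ell}.\tag{2.6}
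$$

**Lemma 2.4.** *The function $G$ is finite, and $\lambda$ is a probability measure charging every point of $\mathbb L$. For $\ell,k\in\mathbb L$,*
$$
u(\ell)\asymp\ell^{-1/2},\qquad T(k)\asymp k^{-1/2},\qquad P(\ell,k)\asymp\frac1{\sqrt{\ell k}}\cdot\frac{\ell}{\ell+k}.\tag{2.7}
$$

*Proof.* By (2.6) and Proposition 2.2,
$$
\sum_\ell u(\ell)z^\ell=\big((1-z)(1-rz)\big)^{-1/2},\qquad r=\frac{S_1-2\sqrt{R_1}}{\gamma}\in[-1,1),
$$
and $r=-1$ exactly in the bipartite case. Cutting a path at its successive strict minima shows that this series also equals $1/(1-\sum_d\lambda(d)z^d)$. Therefore
$$
\sum_d\lambda(d)z^d=1-\sqrt{(1-z)(1-rz)} .
$$
So $\lambda$ has mass one and $\lambda(1)=(1+r)/2$. For $d\ge2$ in $\mathbb L$ we have $u(d)\geq\lambda(d)\ge\nu(-d)>0$. Expanding at $z=1$, and also at $z=-1$ in the bipartite case, gives $u(\ell)\asymp\ell^{-1/2}$ and $\lambda(\ell)\asymp\ell^{-3/2}$ on $\mathbb L$. The estimate for $T$ follows.

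Cutting at the last positive strict minimum gives
$$
P(\ell,k)=\sum_{j=1}^\ell u(\ell-j)\lambda(j+k).
$$
This is of order $\ell^{1/2}k^{-3/2}$ when $k\ge\ell$, and of order $(\ell k)^{-1/2}$ when $k\le\ell$.

Finally, appending a fixed path from $m$ to $0$ shows that $G(\ell,m)\le C_mu(\ell)$. ∎

### 2.4 Estimates on rings

**Lemma 2.5.**

1. *If $H(x,x)\ge1$, then $\sum A_{k,m}x^{k+m}(km)^{-1/2}=\infty$, the sum being over positive even $k,m$.*
2. *We have $H(\gamma,\gamma)\le1$.*
3. *There is $C_0$ such that, for all $m\in\mathbb L$,*
$$
\sum_{k\ge1}k^{-1/2}A_{k,m}\gamma^k\le2\sum_{k\le C_0m}k^{-1/2}A_{k,m}\gamma^k .
$$

*Proof.* 1. Consider i.i.d. vectors equal to $(i,j)$ with probability $h_{i,j}x^{i+j}/H(x,x)$. The two coordinates have the same positive mean. Let $(k_r,m_r)$ be the sum of $r$ such vectors.

For even $r$, both $k_r$ and $m_r$ are even with probability at least $1/4$, because the two halves of the sum are independent and identically distributed modulo $2$. Also $k_r/m_r\to1$ in probability. By (2.1), the series dominates a positive multiple of the sum of $1/r$ over large even $r$.

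2. By (2.2), $\sum A_{k,m}F_kF_m\le F_2<\infty$. By Lemma 2.3 and the first item, $H(x,x)<1$ for all $x<\gamma$.

3. By symmetry $H$ depends on $y$, so $H(\gamma,0)<1$. Choose $x>\gamma$ and $y>0$ with $H(x,y)<1$. Then $A_{k,m}\le Cx^{-k}y^{-m}$. So the terms with $k>C_0m$ add up to at most $Cy^{-m}(\gamma/x)^{C_0m}$.

Suppose that some ring has inner length $m$. Deleting all but at most one of its faces with no inner side leaves a ring with inner length $m$, positive outer length, and at most $m+1$ faces. Hence the full sum is at least $c^m$ for some $c>0$. It remains to take $C_0$ large. ∎

## 3 Typical discs and their perimeters

### 3.1 Concentration estimates

We explore the peeling tree in depth-first order. A bounded function $\varphi$ on discs is **local** if, for some $r$, it depends only on the perimeter and the first $r$ steps. Functions of the first step are local, and so are functions that vanish when $|\mathfrak d|>L$. Write
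$$
D_\varphi(\mathfrak d)=\frac1{|\mathfrak d|}\sum_v\Big(\varphi(\mathfrak d_v)-\mathbb E^{(\ell_v)}[\varphi]\Big).
$$
Let $\Lambda_L(\mathfrak d)$ be the sum of $k+m$ over the loops of $\mathfrak d$ with $k+m>L$.

**Lemma 3.1.** *Let $\varepsilon>0$. The following bounds hold uniformly in $\ell\in\mathbb L$ and $N$.*

1. *For each local $\varphi$ there is $C$ such that $\mathbb P^{(\ell)}(|\mathfrak d|=N,\ |D_\varphi|>\varepsilon)\le Ce^{-N/C}$.*
2. *If $H(\gamma,\gamma)<1$, there are $L=L(\varepsilon)$ and $C$ such that $\mathbb P^{(\ell)}(|\mathfrak d|=N,\ \Lambda_L>\varepsilon N)\le e^{-N/C}$.*

*Proof.* 1. Let $\xi_i$ be the term of the sum attached to the $i$-th node, and $\xi_i=0$ if there is no such node. It is centred given the first $i-1$ steps, and determined by the first $i+r-1$ steps. So, along each residue class modulo $r$, the $\xi_i$ are bounded martingale differences. A disc with $N$ edges has at most $N$ nodes, and Azuma's inequality applies.

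2. By Lemma 2.3, a node of perimeter $\ell'$ makes a loop step with lengths $(k,m)$ with probability
$$
\frac{A_{k,m}F_mF_{\ell'+k-2}}{F_{\ell'}}\le CA_{k,m}\gamma^{k+m}.
$$
Since $H(\gamma,\gamma)<1$, this bound has an exponential moment in $k+m$, of order $\theta>0$ say. So the contribution $X$ of one step to $\Lambda_L$ satisfies $\mathbb E[e^{\theta X}\mid\text{past}]\le e^{\delta_L}$, with $\delta_L\to0$ as $L\to\infty$. The probability is therefore at most $e^{(\delta_L-\theta\varepsilon)N}$. ∎

Only countably many local functions are used below. We fix an enumeration $\varphi_1,\varphi_2,\dots$ of them.

**Definition 3.2.** A deterministic sequence of discs $\mathfrak d$, with sizes $N\to\infty$ and perimeters $o(N)$, is **typical** if:

- $D_{\varphi_j}(\mathfrak d)\to0$ for every $j$;
- when $H(\gamma,\gamma)<1$, we have $\limsup\Lambda_{L(1/j)}(\mathfrak d)/N\le1/j$ for every $j$.

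Typical sequences exist by Lemmas 2.1 and 3.1. The next lemma reduces Theorem A to a statement about them.

**Lemma 3.3.** *Suppose that $X(\mathfrak d)\to x$ along every typical sequence. Then for each $\varepsilon>0$ there is $C$ such that, whenever $\ell\le N/C$,*
$$
\mathbb P^{(\ell)}\big(|\mathfrak d|=N,\ |X-x|>\varepsilon\big)\le Ce^{-N/C}.
$$

*Proof.* For an integer $i$, consider the discs of size $N\ge i$ and perimeter at most $N/i$ such that, for all $j\le i$, we have $|D_{\varphi_j}|\le1/i$ and, when $H(\gamma,\gamma)<1$, $\Lambda_{L(1/j)}\le N/j$.

For some $i$, all these discs satisfy $|X-x|\le\varepsilon$. Otherwise, choosing one exception for each $i$ would produce a typical sequence along which $X\not\to x$. Now apply Lemma 3.1 to these finitely many constraints. ∎

### 3.2 Perimeter frequencies

Let $M(\ell,m)$ be the mean number of children of perimeter $m$ under $\mathbb P^{(\ell)}$.

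**Proposition 3.4.** *Every typical sequence has a subsequence along which, for some summable $\pi:\mathbb L\to\mathbb R_+$ and all $j$,*
$$
\frac1N\sum_v\varphi_j(\mathfrak d_v)\longrightarrow\sum_{\ell\in\mathbb L}\pi(\ell)\,\mathbb E^{(\ell)}[\varphi_j].\tag{3.1}
$$
*Moreover, $\frac13\le\sum_\ell\pi(\ell)\le1$ and $\pi=\pi M$ on $\mathbb L$.*

*Proof.* *Step 1: Large perimeters are rare.* Fix $L$. Let $\varphi(\mathfrak d)=|\mathfrak d'|$ if $\mathfrak d$ has perimeter larger than $2L+2$ and makes a bridge step whose first child $\mathfrak d'$ has at most $L$ edges. Otherwise let $\varphi(\mathfrak d)=0$. This function is local.

A disc with at most $L$ edges contains no node of perimeter larger than $2L$. So the discs $\mathfrak d'$ counted at different nodes are disjoint, and $\sum_v\varphi(\mathfrak d_v)\le N$.

Write $p(\mathfrak d')$ for the perimeter of $\mathfrak d'$. For $\ell>2L+2$, Lemma 2.3 gives
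$$
\mathbb E^{(\ell)}[\varphi]=\sum_{|\mathfrak d'|\le L}|\mathfrak d'|\,\mathsf w(\mathfrak d')\frac{F_{\ell-p(\mathfrak d')-2}}{F_\ell}\ \ge\ c\sum_{|\mathfrak d'|\le L}|\mathfrak d'|\,\mathsf w(\mathfrak d')\gamma^{-p(\mathfrak d')}=:a_L .
$$
A disc of positive perimeter has at least half as many edges as vertices. By (2.6) and (2.7), $\lim_La_L\ge\frac c2\sum_{j\ge1}u(j)=\infty$. Since the sequence is typical,
$$
\limsup\frac1N\#\{v:\ell_v>2L+2\}\le\frac1{a_L}\xrightarrow[L\to\infty]{}0 .
$$

*Step 2: Invariance.* Extract a subsequence along which $N^{-1}\#\{v:\ell_v=\ell\}\to\pi(\ell)$ for each $\ell$. Step 1 and typicality give (3.1). The number of nodes lies between $N/3$ and $N$, which bounds $\sum\pi(\ell)$.

Every node except the root is the child of another node. So (3.1), applied to the number of children of perimeter $m$, yields $\pi(m)=\pi M(m)$. ∎

## 4 The invariant measure of the spine

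In this section, $\pi$ is a non-negative summable solution of $\pi=\pi M$ on $\mathbb L$. We show that it is unique up to a constant factor.

### 4.1 From peeling steps to nested loops

Define the frequency of inner discs of perimeter $m\in\mathbb L$ by
$$
\sigma(m)=\sum_\ell\pi(\ell)\,\mathbb P^{(\ell)}(\text{the first step is a loop step with inner length }m).
$$
Set $y=\pi/f$ and $s=\sigma/f$. For $\ell,m\in\mathbb L$, let
$$
K(\ell,m)=\frac12\sum_{k\ge1}P(\ell,k)A_{k,m}\gamma^{k+m},\qquad B(m)=\frac12\sum_{k\ge1}T(k)A_{k,m}\gamma^{k+m}.
$$
Only $k\in\mathbb L$ contribute, since $A_{k,m}>0$ implies $\hat q_k>0$. The mean number of outermost loops of inner length $m$ under $\mathbb P^{(\ell)}$ is $K(\ell,m)f_m/f_\ell$. In the rigid model, the spine chain of [ADH26] is therefore a Doob transform of $K$.

Finally, let $G^\uparrow(j,m)$ be the total weight of paths from $j$ to $m$ that stay in $[j,\infty)$, and set $y_*=\sum_{j\in\mathbb L}G^\uparrow(j,\cdot)$.

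**Proposition 4.1.** *There is $\alpha\ge0$ such that*
$$
y=sG+\alpha y_*,\qquad s=sK+\alpha B .\tag{4.1}
$$
*If $H(\gamma,\gamma)=1$, then $\alpha=0$.*

One should think of $\alpha$ as the contribution of an infinite cluster. We use Shanbhag's lemma [Sha77]: *if $(\rho_j)_{j\ge0}$ and $(w_d)_{d\ge0}$ are non-negative sequences with $w_1>0$, $\rho\not\equiv0$ and $\rho_j=\sum_dw_d\rho_{j+d}$ for all $j$, then $\rho_j=\rho_0\theta^j$ for some $\theta>0$ with $\sum_dw_d\theta^d=1$.*

*Proof.* *Step 1: The harmonic part.* Let $\nu_+(\ell,m)=\nu(m-\ell)$ on $\mathbb L\times\mathbb L$. The equation $\pi=\pi M$ reads $y=y\nu_++s$. Iterating it gives
$$
y=sG+y_0,\qquad y_0:=\lim_iy\nu_+^i,
$$
and $y_0=y_0\nu_+$ by dominated convergence.

On $\{y_0>0\}$, consider the Markov chain that jumps from $m$ to $\ell$ with probability $y_0(\ell)\nu(m-\ell)/y_0(m)$. Since $G$ is finite, it visits each state finitely often, so it tends to infinity. Let $\rho(j)$ be $y_0(j)$ times the probability that the chain started at $j$ is larger than $j$ at all positive times.

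Cut the trajectory at the last visit to its minimum. Do this first over all times, and then over positive times. This gives
$$
y_0(m)=\sum_{j\in\mathbb L}\rho(j)G^\uparrow(j,m),\qquad \rho(j)=\sum_{d\in\mathbb L}\lambda(d)\rho(j+d).
$$
By Lemma 2.4, $\lambda$ is a probability measure charging $\min\mathbb L$. Shanbhag's lemma, applied after halving indices in the bipartite case, shows that $\rho$ is a constant $\alpha$. Hence $y_0=\alpha y_*$.

*Step 2: The equation for $s$.* For $k\ge0$, let $\Phi(k)=\sum_\ell y(\ell)\nu(-\ell-k)$. By Step 1,
$$
\Phi(k)=\sum_\ell s(\ell)P(\ell,k)+\alpha T(k).\tag{4.2}
$$
For $k\ge1$ we have $F_{\ell+k-2}=\frac12\nu(-\ell-k)\gamma^{\ell+k}$. So the definition of $\sigma$ reads
$$
s(m)=\frac12\sum_{k\ge1}A_{k,m}\gamma^{k+m}\Phi(k).
$$
Substituting (4.2) gives $s=sK+\alpha B$.

*Step 3: Counting vertices.* A node has at most two children, so $\Phi(0)\le\sum_\ell\pi(\ell)M(\ell,0)<\infty$. By (4.2) and the inequality $s\ge\alpha B$,
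$$
\alpha\sum_{m\in\mathbb L}B(m)u(m)\le\Phi(0)<\infty .
$$
When $H(\gamma,\gamma)=1$, the series diverges by (2.7) and Lemma 2.5(1). This forces $\alpha=0$. ∎

### 4.2 Uniqueness

**Theorem 4.2.** *Any two non-zero, non-negative, summable solutions of $\pi=\pi M$ are proportional.*

*Proof.* By (4.1), $\pi$ is a linear function of $(s,\alpha)$. So it suffices to show that the non-negative finite solutions $(s,\alpha)$ of $s=sK+\alpha B$ lie on one half-line. The argument follows the classical route through a boundary Harnack inequality.

Let $\mathbb M=\{m\in\mathbb L:B(m)>0\}$. This set is infinite, as one sees from rings alternating faces of types $(a,b)$ and $(b,a)$. For any non-zero solution, $s$ is positive on $\mathbb M$ and vanishes elsewhere.

*Step 1: Crossing a level.* By (2.7) and Lemma 2.5(3), there is $C$ such that
$$
C^{-1}\ell^{-1/2}B(m)\le K(\ell,m)\le C\ell^{-1/2}B(m)\qquad\text{for all }\ell\ge m\text{ in }\mathbb L .\tag{4.3}
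$$
Fix a non-zero solution and a level $r>\min\mathbb M$. Let $K_r$ be the restriction of $K$ to the finite set $\mathbb M_r=\mathbb M\cap[1,r)$. On this set,
$$
s=sK_r+I,\qquad I(m):=\alpha B(m)+\sum_{\ell\ge r}s(\ell)K(\ell,m).
$$
By (4.3), $I$ lies between $C^{-1}\beta_rB$ and $C\beta_rB$, where
$$
\beta_r=\alpha+\sum_{\ell\ge r}s(\ell)\ell^{-1/2}\in(0,\infty).
$$
Since $I>0$ on a finite set, $sK_r\le(1-\delta)s$ for some $\delta>0$. Hence $s=I\sum_iK_r^i$. So, on $\mathbb M_r$, the function $s/\beta_r$ is within a factor $C$ of $B\sum_iK_r^i$, which does not depend on the solution.

Letting $r\to\infty$, we find that any two non-zero solutions satisfy
$$
\sup_{\mathbb M}\frac{s_1}{s_2}\le C^4\inf_{\mathbb M}\frac{s_1}{s_2}.\tag{4.4}
$$

*Step 2: Some solution has $\alpha>0$.* Then $s_*=B\sum_iK^i$ is finite, and $(s_*,1)$ is a solution. For any solution $(s,\alpha)$, the difference $s'=s-\alpha s_*$ is non-negative and satisfies $s'=s'K$. By (4.4), $s'\le C's_*$ for some finite $C'$. Hence $s'=s'K^i\le C's_*K^i\to0$, and $(s,\alpha)=\alpha(s_*,1)$.

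*Step 3: All solutions have $\alpha=0$.* Given two non-zero solutions, let $\theta=\inf_{\mathbb M}s_1/s_2$. Then $s_1-\theta s_2$ is a non-negative solution whose ratio to $s_2$ has infimum zero. By (4.4), it vanishes. ∎

## 5 Classification into good or bad faces

We now fix a typical sequence. Until Corollary 5.2, we also assume that (3.1) holds along it.

### 5.1 Long loops

**Proposition 5.1.** *We have $\lim_{L\to\infty}\limsup\Lambda_L/N=0$.*

*Proof.* If $H(\gamma,\gamma)<1$, this is part of Definition 3.2. By Lemma 2.5(2), the only other case is $H(\gamma,\gamma)=1$. Then $y=sG$ by Proposition 4.1.

Let $\mathsf g(\mathfrak d)$ be the number of edges in the gasket of $\mathfrak d$. Multiplying $y=sG$ by $f$, summing, and using (2.6), we get
$$
\sum_\ell\pi(\ell)=\sum_m\sigma(m)\,\mathbb E^{(m)}[\mathsf g].\tag{5.1}
$$

Call a cluster *small* if it is the gasket of an inner child with at most $L$ edges. Consider the function equal to $\mathsf g(\mathfrak d')$ when the first step is a loop step whose inner child $\mathfrak d'$ has at most $L$ edges, and to $0$ otherwise. It is local. By (3.1), the number of edges in small clusters, divided by $N$, tends to
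$$
\sum_m\sigma(m)\,\mathbb E^{(m)}\big[\mathsf g;\ |\mathfrak d|\le L\big].
$$
The number of uncrossed edges, divided by $N$, tends to $\sum\pi(\ell)$. By (5.1), the number $E_L$ of uncrossed edges outside small clusters satisfies $\lim_L\lim E_L/N=0$.

If a loop has $k+m>4L$, its longer contour has length larger than $2L$, so it borders a cluster that is not small. Each edge has two sides, and therefore $\Lambda_{4L}\le4E_L$. ∎

**Corollary 5.2.** *There is a single $\pi$ such that (3.1) and Proposition 5.1 hold along every typical sequence. Moreover, $\pi(2)>0$.*

*Proof.* Let $J(\mathfrak d)$ be the number of edges erased in the first step, so that $\sum_vJ(\mathfrak d_v)=N$. Apply (3.1) to truncations of $J$, and use Proposition 5.1 to remove the truncation. This gives
$$
\sum_\ell\pi(\ell)\,\mathbb E^{(\ell)}[J]=1 .
$$
With Theorem 4.2, this determines $\pi$, so the limit does not depend on the subsequence.

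From any perimeter, a loop step with a standard ring followed by a bridge step produces a disc of perimeter $2$ with positive probability. Hence $\pi(2)>0$. ∎

### 5.2 Bad faces

**Definition 5.3.** A face of $\mathfrak d$ is **$L$-good** if it is an internal face of some $\mathfrak d_v$ with $|\mathfrak d_v|\le L$. All other faces, including the root face, are **$L$-bad**. Let $\mathrm{Bad}_L$ be the sum of the degrees of the $L$-bad faces.

**Lemma 5.4.** *Along every typical sequence, $\lim_{L\to\infty}\limsup\mathrm{Bad}_L/N=0$.*

*Proof.* A bad internal face is discovered at a node $v$ with $|\mathfrak d_v|>L$. For every $L'\ge1$, it follows that
$$
\mathrm{Bad}_L\le\text{perimeter}+\Delta\Big(L'\,\#\{v:|\mathfrak d_v|>L\}+\Lambda_{L'}\Big).
$$
By (3.1), $N^{-1}\#\{v:|\mathfrak d_v|>L\}$ tends to $\sum_\ell\pi(\ell)\mathbb P^{(\ell)}(|\mathfrak d|>L)$, which vanishes as $L\to\infty$. Then let $L'\to\infty$ and use Proposition 5.1. ∎

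### 5.3 Frequencies of dual balls

The *dual ball* $B^\dagger_r(\mathfrak d,e)$ consists of the faces within dual distance $r$ of the face on the left of $e$, together with their crossed sides and the way their sides are glued to each other. For each $r$ there are finitely many dual balls avoiding the root face.

**Proposition 5.5.** *For each such ball $\mathfrak b$, there is a number $p(\mathfrak b)$ such that, along every typical sequence,*
$$
\frac1{2N}\#\{e:B_r^\dagger(\mathfrak d,e)=\mathfrak b\}\longrightarrow p(\mathfrak b).
$$

*Proof.* For a disc $\mathfrak d'$, let $g(\mathfrak d')$ count the oriented edges whose dual ball in $\mathfrak d'$ avoids the root face and equals $\mathfrak b$. Consider the maximal discs $\mathfrak d_v$ among those with at most $L$ edges. They are disjoint, so two adjacent good faces lie in the same one. A dual ball made of good faces is therefore read inside one maximal disc. Since internal faces have degree at most $\Delta$,
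$$
0\le\#\{e:B_r^\dagger(\mathfrak d,e)=\mathfrak b\}-\sum_{v\text{ maximal}}g(\mathfrak d_v)\le C_r\,\mathrm{Bad}_L .
$$
By telescoping,
$$
\sum_{v\text{ maximal}}g(\mathfrak d_v)=\sum_v\mathbf 1_{\{|\mathfrak d_v|\le L\}}\Big(g(\mathfrak d_v)-\sum_{\mathfrak d'\text{ child of }\mathfrak d_v}g(\mathfrak d')\Big).
$$
The summand is a local function. After division by $2N$, the sum converges to a limit depending only on $\pi$, $L$ and $\mathfrak b$. We conclude by letting $L\to\infty$ and using Lemma 5.4. ∎

## 6 Proofs of the main results

### 6.1 Convergence for the dual distance

By Lemma 2.1 and (2.3), $\mathbb P^{(2)}(|\mathfrak d|=N+1)=e^{-o(N)}$. So the bound of Lemma 3.3 remains true, with a larger $C$, after conditioning on the size.

It then passes to $\mathfrak m_N$. Indeed, opening the root edge changes the count of any dual ball by $O_r(1)$. Moreover, an event that does not depend on the root is at most three times as likely as its intersection with the event that the root edge is uncrossed.

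We obtain the estimate of Theorem A for dual balls, with limits $p(\mathfrak b)$. These limits are consistent probability distributions on finite sets. They define an infinite gluing of polygons $\mathfrak m_\infty$, which is the limit of $\mathfrak m_N$ for the dual distance. At this stage its vertices could have infinite degree.

### 6.2 Vertex degrees

The first lemma is an exchange argument in the manner of Kesten [Kes63].

**Lemma 6.1.** *For each fixed $d\ge0$, $\limsup_NZ_{N+d}/Z_N\le3$.*

*Proof.* We may assume that there are discs $\mathfrak a,\mathfrak a'$ of perimeter $2$ with $|\mathfrak a'|-|\mathfrak a|=d$, since otherwise the ratio is zero. Let $\mathsf n_N(\mathfrak a)$ be the mean number of nodes with $\mathfrak d_v=\mathfrak a$, under $\mathbb P^{(2)}$ conditioned on size $N$. Replacing $\mathfrak a$ by $\mathfrak a'$ at a marked node is a bijection, so
$$
Z_{2,N}\,\frac{\mathsf n_N(\mathfrak a)}{\mathsf w(\mathfrak a)}=Z_{2,N+d}\,\frac{\mathsf n_{N+d}(\mathfrak a')}{\mathsf w(\mathfrak a')} .
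$$
By Corollary 5.2 and Lemma 3.3, both fractions are equivalent to $N\pi(2)/F_2$. Hence $Z_{2,N+d}/Z_{2,N}\to1$, and (2.3) concludes. ∎

Let $D_N$ be the number of distinct edges incident to the root vertex $\rho$ of $\mathfrak m_N$. The degree of $\rho$ is at most $2D_N$.

**Proposition 6.2.** *There is $C$ such that $\limsup_N\mathbb E\binom{D_N-1}{j-1}\le C^j$ for all $j\ge2$.*

*Proof.* Choose $j$ distinct edges incident to $\rho$, one of which is the root edge. For each, fix an end at $\rho$, taking the origin for the root edge. We modify the map in two steps.

*Step 1: Reducing to uncrossed edges.* Take a strip of two consecutive faces of type $(a,b)$. Fold its side of length $2a$ onto itself, and do the same with its side of length $2b$. The result is a patch bounded by two crossed edges. One of its two boundary vertices is incident to an uncrossed edge, because $a\ge1$.

Open each chosen crossed edge and insert this patch, with that vertex at the chosen end. The loop now runs through the patch, and the number of loops is unchanged. Replace the chosen edge by the new uncrossed edge at $\rho$.

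*Step 2: Splitting the vertex.* Double the $j$ chosen edges, which are now all uncrossed. Split $\rho$ into $j$ vertices, so that the $j$ faces of degree $2$ merge into one face of degree $2j$. Fill this face with the standard ring of order $j$, after folding pairs of adjacent outer edges so that its boundary is a simple cycle of length $2j$. Root the new map at a fixed edge of this ring, next to the old root edge.

*Step 3: Counting.* The weight has been multiplied by at least $C^{-j}$. The number of added edges takes at most $j+1$ values $d_0,\dots,d_j$, which do not depend on $N$.

The new root locates the inserted ring. So the operation can be undone once we know which of the $j$ edges were crossed, and it is at most $2^j$-to-one. Therefore
$$
Z_N\,\mathbb E\binom{D_N-1}{j-1}\le(2C)^j\sum_{i=0}^jZ_{N+d_i},
$$
and Lemma 6.1 gives the claim. ∎

### 6.3 Conclusion

*Proof of Theorem A.* The number of edges at the root vertex is the increasing limit of the numbers seen in dual balls. So its value $D_\infty$ in $\mathfrak m_\infty$ satisfies $\mathbb E\binom{D_\infty-1}{j-1}\le C^j$. Summing over $j$ gives $\mathbb E[(1+\delta)^{D_\infty}]<\infty$ for small $\delta>0$.

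Dual degrees are bounded and the root is uniform. So, for any $r$ and $L$, the probability that some vertex met by $B^\dagger_r(\mathfrak m_N)$ has degree larger than $L$ is at most $C_r$ times the probability that the root vertex does. Hence all vertices of $\mathfrak m_\infty$ have finite degree almost surely.

It follows that, given $r$ and $\varepsilon$, there is $r'$ such that, with probability at least $1-\varepsilon$, the ball $B^\dagger_{r'}(\mathfrak m_\infty)$ contains all faces incident to a vertex of $B_r(\mathfrak m_\infty)$. On this event the dual ball determines $B_r$. The estimate for $B_r$ now follows from the estimates for the finitely many dual balls of radius $r'$. In the same way, the frequencies of the balls $B_r$ converge along every typical sequence. ∎

*Proof of Theorem B.* The exponential tail was proved above. By Gurel-Gurevich and Nachmias [GGN13], a distributional limit of finite planar graphs, rooted according to the stationary measure, is almost surely recurrent if its root degree has an exponential tail. This applies to $\mathfrak m_\infty$, and to its dual, which has bounded degrees.

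Along a typical sequence, at most $C_r\Lambda_L$ oriented edges have a dual $r$-ball meeting a loop with more than $L$ faces. By Proposition 5.1, all loops of $\mathfrak m_\infty$ are finite.

For one-endedness, let $\mathcal E_{r,L}$ be the following event: there is a connected set of vertices $\Gamma$, disjoint from $B_r$, such that $\Gamma$ and the component of the root in the complement of $\Gamma$ have at most $L+1$ vertices in total. This event is determined by a ball of finite radius.

It holds at every oriented edge such that all faces incident to a vertex of $B_r$ are $L$-good. Indeed, we can take for $\Gamma$ the boundary of the maximal small disc containing these faces. By Lemma 5.4 and the choice of $r'$ above, $\mathfrak m_\infty$ satisfies $\mathcal E_{r,L}$ with probability tending to $1$ as $L\to\infty$.

On $\mathcal E_{r,L}$, every infinite component of the complement of $B_r$ meets $\Gamma$. Since $\Gamma$ is connected, there is only one such component. ∎

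*Proof of Theorem C.* The free energy $\mathcal F$ exists by the proof of Lemma 2.1. It is convex in the logarithms of $n$ and of the non-zero weights.

Let $X_N\le2N$ be the number of loops of $\mathfrak m_N$, or its number of faces of a given kind. Along typical sequences, the first is controlled by (3.1) and the second by Proposition 5.5. So there is $x$ such that, for each $\varepsilon>0$,
$$
\mathbb P(|X_N/N-x|>\varepsilon)\le Ce^{-N/C}.
$$
Multiplying the corresponding weight by $e^t$ changes $\mathcal F$ by $\lim N^{-1}\ln\mathbb E[e^{tX_N}]$. For $|t|\le1/(8C)$, this limit is within $\varepsilon|t|$ of $tx$. Hence all partial derivatives of $\mathcal F$ exist everywhere. A convex function with this property is continuously differentiable. ∎

*Proof of Corollary D.* Here $H(x,y)=hxy$. By [ADH26, Section 1.1], the $F_{2p}$ are finite and equal to $h^{-p}$ up to subexponential factors. Thus $H(\gamma,\gamma)=h\gamma^2=1$.

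Rescaling by any $t>1$ would increase $h$ without decreasing $\gamma$. By Lemma 2.5(2), whose proof only uses the finiteness of the $F_\ell$, this finiteness would then fail. So the weights are already normalised as in Lemma 2.1.

By [ADH26, Theorem A], the number of vertices divided by $p^{\theta+o(1)}$, for some $\theta>1$, converges in distribution to a positive random variable. In particular $|\mathfrak d|/p\to\infty$ in probability. It remains to sum the bound of Lemma 3.3, with $\ell=2p$, over $N\ge2Cp$. ∎
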